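\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\PLn}{\mathcal{P}_{L,n}}
\newcommand{\gdo}{\mathcal{O}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\newcommand{\dd}{\textup{d}}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[]{Gamma quotients, Pad\'e approximation and linear independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

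\begin{abstract}
The multiple zeta values in Sorokin's proof of the transcendence of $\pi$ are, up to sign,
the Taylor coefficients of $1/(\Gamma(1+x)\Gamma(1-x))$. We prove a linear independence
theorem for quotients of Gamma functions that the reflection formula does not simplify.
For any non-degenerate such quotient in two variables, with rational parameters, the Taylor
coefficients of degree at most $s$ span a $\Q$-vector space of dimension $\gg s/\log s$.
For products of reciprocal Gamma functions the dimension is $\gg s$. The proof rests on a
multipoint Pad\'e approximation problem built from a basis of this vector space.
As an application, for every positive rational number $a$, at least a constant times
$\sqrt{s/\log s}$ of the numbers $\Gamma(a),\Gamma'(a),\ldots,\Gamma^{(s)}(a)$ are linearly
independent over $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove an almost linear lower bound for the dimension of the $\Q$-vector
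space spanned by the first Taylor coefficients of a quotient of Gamma functions in two
variables. Let us first recall where the question comes from. Sorokin~\cite{sorokin}
obtained the transcendence of $\pi$ from a Pad\'e approximation problem attached to the
coefficients of
\begin{equation}\label{eq:even}
\frac1{\Gamma(1+x)\Gamma(1-x)}=\frac{\sin \pi x}{\pi x}
=\sum_{k\ge0}(-1)^k\zeta(\{2\}_k)\,x^{2k}.
\end{equation}
Those of degree at most $s$ span a $\Q$-vector space of dimension $\lfloor s/2\rfloor+1$.
Fischler and Rivoal~\cite{firi} solved a problem of Sorokin's type that produces odd zeta
values, and asked whether such problems could lead to linear independence results for them.
The odd counterpart of \eqref{eq:even} is
\begin{equation}\label{eq:odd}
e^{-2\gamma x}\,\frac{\Gamma(1-x)}{\Gamma(1+x)}
=\exp\bigg(2\sum_{k\ge1}\frac{\zeta(2k+1)}{2k+1}\,x^{2k+1}\bigg),
\end{equation}
where $\gamma$ is Euler's constant, and it is not an elementary function.

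The known results concern the {\em logarithm} of \eqref{eq:odd}. Ball and
Rivoal~\cite{BR,rivoal} proved that the odd zeta values up to $\zeta(s)$ span a space of
dimension $\gg\log s$, and Fischler~\cite{fischler} improved this to $\gg\sqrt{s/\log s}$;
see \cite{FLSZ} for the number of irrational values among them. There is also a bound of
order $\log s$ for series attached to an arbitrary non-polynomial $G$-function~\cite{firiG}.
These theorems do not apply to the coefficients of a Gamma quotient such as \eqref{eq:odd},
because taking the exponential does not respect linear relations. For the Gamma function
itself, Rivoal~\cite{rivoalgamma} proved transcendence results in which its derivatives are
paired with constants of Gompertz type. Powers~\cite{powers} showed that infinitely many
$\Gamma^{(k)}(a)$ are transcendental when $2a$ is an integer, and that for other rational
$a$ this holds at one at least of the points $a$ and $1-a$. As far as we know, it was open
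whether the numbers $\Gamma^{(k)}(1/3)$, or the coefficients of \eqref{eq:odd}, span a space
of infinite dimension.

\bigskip

We need some notation. A {\em Gamma quotient} is a function
\begin{equation}\label{eq:quot}
f(x)=e^{cx}\prod_{i}\Gamma(a_i+b_ix)^{\varepsilon_i},
\end{equation}
where the product is finite, $c\in\C$, $a_i\in\Q\setminus\{0,-1,-2,\ldots\}$,
$b_i\in\Q\setminus\{0\}$ and $\varepsilon_i=\pm1$. For $\xi\in\Q$ we let
$$
\nu_f(\xi):=\sum_{i\,:\,a_i+b_i\xi\in\Z}\varepsilon_i\sgn(b_i).
$$
We call $f$ {\em non-elementary} if $\nu_f$ is not identically zero. For instance
$\Gamma(a+x)$ and \eqref{eq:odd} are non-elementary, whereas $\Gamma(2+x)/\Gamma(1+x)$ and
\eqref{eq:even} are not. If $F$ is holomorphic at the origin, in one or two variables, we
write $E_s(F)$ for the $\Q$-vector space spanned by its Taylor coefficients of total degree
at most~$s$.

\begin{theo}\label{theo:1}
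Let $\ell_1,\ldots,\ell_q$ be pairwise linearly independent linear forms in $x,y$ with
rational coefficients. Let $f_1,\ldots,f_q$ be Gamma quotients, at least two of which are
non-elementary, and let
$$
F(x,y)=f_1\big(\ell_1(x,y)\big)\cdots f_q\big(\ell_q(x,y)\big).
$$
There is a constant $\kappa>0$, depending only on $F$, such that for any $s\ge2$:
\begin{itemize}
\item[$(i)$] $\dim_\Q E_s(F)\ge \kappa\, s/\log s$;
\item[$(ii)$] $\dim_\Q E_s(F)\ge \kappa\, s$ if all exponents $\varepsilon_i$ in
$f_1,\ldots,f_q$ are equal to $-1$.
\end{itemize}
\end{theo}

Thus the linear growth that \eqref{eq:even} gives for $1/(\Gamma(1+x)\Gamma(1+y))$ holds,
with the loss of at most a logarithm, for quotients to which the transcendence of $\pi$
cannot be applied. With $F(x,y)=f(x)f(y)$ we obtain a bound of order $\sqrt{s/\log s}$ for
every non-elementary Gamma quotient $f$ in one variable. This falls short of an almost
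linear bound for the odd zeta values themselves, and we do not improve Fischler's bound for
them (see \S~\ref{sec:beyond}).

\medskip

The proof uses no linear independence criterion. We choose a basis $\theta_1,\ldots,\theta_d$
of $E_s(F)$ and write $F=\theta_1\Psi_1+\cdots+\theta_d\Psi_d$ up to degree $s$, with
polynomials $\Psi_\alpha$ over $\Q$. We then solve a Pad\'e approximation problem whose
unknown is a differential operator, and whose conditions eliminate $\Psi_2,\ldots,\Psi_d$ at
many consecutive integers. In two variables there are about $s^2$ partial derivatives,
which leaves room to eliminate a number of components proportional to $s$. The remainders
give a non-zero integer determinant, which is too small unless $d$ is large.

Several ingredients are classical. The denominators of Lemma~\ref{lem:poch} are of the kind
introduced by Fel'dman (see~\cite{wald}), and similar ones are essential in~\cite{fischler}.
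Lemma~\ref{lem:stable} develops the residue argument behind H\"older's theorem on the Gamma
function~\cite{holder}, and \S~\ref{sec:first} is a difference analogue of part of
Shidlovskii's lemma~\cite{shid}. The last step is an estimate for an interpolation
determinant in the manner of Laurent~\cite{laurent}. Determinants of growing size are also
used for zeta values in~\cite{fauzan,FLSZ}.

\bigskip

In \S~\ref{sec:appl} we derive the applications from Theorem~\ref{theo:1}.
Section~\ref{sec:general} contains a normal form for $F$ and the estimates we need. In
\S~\ref{sec:stable} we study spaces of differential operators that are stable under the
functional equation of $F$. Theorem~\ref{theo:1} is proved in \S~\ref{sec:proof}: two
reductions solve the Pad\'e problem, and two further steps deal with the determinant.
Finally, \S~\ref{sec:beyond} explains what is missing for the odd zeta values.

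\section{Derivatives of the Gamma function and other applications}\label{sec:appl}

\begin{coro}\label{coro:1}
If $f$ is a non-elementary Gamma quotient then $\dim_\Q E_s(f)\gg\sqrt{s/\log s}$.
If moreover all its exponents are $-1$, then $\dim_\Q E_s(f)\gg\sqrt s$.
\end{coro}

\begin{proof}
Let $F(x,y)=f(x)f(y)$. The space $E_s(F)$ is spanned by products of two elements of
$E_s(f)$, so that $\dim E_s(F)\le(\dim E_s(f))^2$. Now apply Theorem~\ref{theo:1}.
\end{proof}

For $f(x)=\Gamma(a+x)$ we have $\nu_f(-a)=1$. Applying Theorem~\ref{theo:1} to
$\Gamma(a+x)\Gamma(a+y)$ and to Euler's integral
$\Gamma(a+x)\Gamma(b+y)/\Gamma(a+b+x+y)$, we get the following result.

\begin{coro}\label{coro:2}
For any positive rational numbers $a$ and $b$, we have
\begin{align*}
\dim_\Q\Span_\Q\big\{\Gamma^{(k)}(a):\ k\le s\big\}&\gg\sqrt{\frac{s}{\log s}},\\
\dim_\Q\Span_\Q\big\{\Gamma^{(k)}(a)\Gamma^{(l)}(a):\ k+l\le s\big\}&\gg\frac{s}{\log s},\\
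\dim_\Q\Span_\Q\Big\{\int_0^1t^{a-1}(1-t)^{b-1}\log^k(t)\log^l(1-t)\,\dd t:\ k+l\le s\Big\}
&\gg\frac{s}{\log s}.
\end{align*}
In particular $\Gamma^{(k)}(a)/\Gamma(a)$ is irrational for infinitely many $k$. With
$1/\Gamma$ in place of $\Gamma$, the first two bounds hold without the logarithm.
\end{coro}

For the function $f$ in \eqref{eq:odd} we have $\nu_f(0)=-2$. Hence its coefficients of
degree at most $s$, which form one explicit polynomial in odd zeta values in each weight,
span a space of dimension $\gg\sqrt{s/\log s}$. Theorem~\ref{theo:1} also applies to
$f(x)f(y)f(-x-y)$, known in physics as the Virasoro--Shapiro amplitude.

\section{General results on Gamma quotients}\label{sec:general}

From now on $F$ is as in Theorem~\ref{theo:1}. The letters $C,C_1,C_2$ denote positive
constants that depend only on $F$; the value of $C$ may change from line to line.

\subsection{A normal form}

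A change of variables in $\mathrm{GL}_2(\Q)$ does not modify $E_s(F)$. We use this freedom
to choose a suitable direction for the first variable.

\begin{lem}\label{lem:normal}
After such a change of variables we have
\begin{equation}\label{eq:normal}
F(x,y)=e^{cx+c'y}\prod_{i=1}^r\Gamma(a_i+b_ix+b'_iy)^{\varepsilon_i}
\end{equation}
with $b_i\in\Z\setminus\{0\}$ and $b'_i\in\Z$, and the vectors
$$
\bnu(\xi):=\sum_{i\,:\,a_i+b_i\xi\in\Z}\varepsilon_i\sgn(b_i)\,\Big(1,\frac{b'_i}{b_i}\Big),
\qquad\xi\in\Q,
$$
span $\Q^2$.
\end{lem}

\begin{proof}
Rescaling the variable of each $f_h$, and then $(x,y)$, we may assume that the slopes in
each $f_h$ and the coefficients of each $\ell_h$ are integers. The functions
$\nu_h=\nu_{f_h}$ are then $1$-periodic, and vanish outside $\delta_0^{-1}\Z$ for some
integer $\delta_0\ge1$. Choose distinct primes $p_1,\ldots,p_q$ that divide neither
$\delta_0$ nor any of the determinants $\det(\ell_h,\ell_k)$, $h\ne k$. By the Chinese
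remainder theorem there is a vector $v\in\Z^2$ whose reduction modulo $p_h$ is a non-zero
element of the kernel of $\ell_h$, for every $h$. The integer $v_h=\ell_h(v)$ is divisible by
$p_h$ and by no other $p_k$; since $q\ge2$, it is not zero. Complete $v$ to a basis of
$\Q^2$ with an integer vector. In the new coordinates $\ell_h=v_hx+v'_hy$ with $v'_h\in\Z$,
so that \eqref{eq:normal} holds and
$$
\bnu(\xi)=\sum_{h=1}^q\sgn(v_h)\,\nu_h(v_h\xi)\,\Big(1,\frac{v'_h}{v_h}\Big).
$$
Suppose that $\nu_h(\xi_0)\ne0$. Replacing $\xi_0$ with $\xi_0+1$ if necessary, we may
assume that $\xi_0$ is a $p_h$-adic unit. For $\xi=\xi_0/v_h$ and $k\ne h$, the number
$v_k\xi$ has negative $p_h$-adic valuation, whence $\nu_k(v_k\xi)=0$. Therefore $\bnu(\xi)$
is a non-zero multiple of $(v_h,v'_h)$. This applies to two values of $h$, and the lemma
follows.
\end{proof}

We keep this normal form, and let $B=\max_i|b_i|$ and $\beta=\sum_i\varepsilon_ib_i$.

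\subsection{The shifted quotient}\label{sec:shift}

Let $n$ be a large integer, $N=6Bn$, and
$$
G(x,y):=e^{cx+c'y}\prod_{i=1}^r\Gamma(a_i+b_ix+b'_iy+\varepsilon_iN)^{\varepsilon_i}.
$$
For $0\le j<n$ we put $m_{i,j}=N+\varepsilon_ib_ij$, an integer between $5Bn$ and $7Bn$.
With $z_i=a_i+b_it+b'_iy$ and $(z)_m=z(z+1)\cdots(z+m-1)$, we define
$$
W_j(t,y):=\prod_{\varepsilon_i=1}(z_i)_{m_{i,j}}\prod_{\varepsilon_i=-1}(z_i-m_{i,j})_{m_{i,j}}
\in\Q[t,y],\qquad w_j:=\prod_{i=1}^rm_{i,j}!\,.
$$
The functional equation of $\Gamma$ gives
\begin{equation}\label{eq:GW}
G(j+t,y)=e^{cj}\,W_j(t,y)\,F(t,y).
\end{equation}
Since a Pochhammer symbol has simple zeros, $W_j(t,0)$ vanishes to order at most $r$ at
$t=0$. Since $m!\ge(m/e)^m$ and $m_{i,j}\ge en$, we also have
\begin{equation}\label{eq:wj}
w_j\ge n^{\beta j+rN}.
\end{equation}

Let $I_i=\{0,\ldots,b_i-1\}$ if $b_i>0$, and $I_i=\{b_i,\ldots,-1\}$ if $b_i<0$. Then
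\begin{equation}\label{eq:rho}
\rho(x,y):=e^{-c}\,\frac{G(x+1,y)}{G(x,y)}
=\prod_{i=1}^r\prod_{m\in I_i}(a_i+b_ix+b'_iy+\varepsilon_iN+m)^{\varepsilon_i\sgn(b_i)},
\end{equation}
and \eqref{eq:GW} shows that
\begin{equation}\label{eq:recW}
W_{j+1}(t,y)=\rho(j+t,y)\,W_j(t,y)\qquad(0\le j\le n-2).
\end{equation}
We denote by $\Pi(x)$ the product of all the linear factors in \eqref{eq:rho}, taken at $y=0$
and with exponent $1$. It has degree at most $rB$, and no zero in $[0,n]$ when $n$ is large.

\subsection{Arithmetic and analytic estimates}

Let $\delta\ge1$ be a common denominator of the $a_i$, let $d_m=\mathrm{lcm}(1,\ldots,m)$
with $d_0=1$, and put
$$
\Delta_{s,n}:=\delta^{14Bn}\prod_{k=1}^sd_{\lfloor 7Bn/k\rfloor}.
$$
Chebyshev's bound $\log d_m=\gdo(m)$ gives $\log\Delta_{s,n}\le Cn\log s$ for $s\ge2$.

\begin{lem}\label{lem:poch}
Let $a\in\delta^{-1}\Z$, $0\le m\le7Bn$ and $0\le k\le s$. The coefficient of $z^k$ in
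$(a+z)_m/m!$ belongs to $\Delta_{s,n}^{-1}\Z$, and has absolute value at most
$2^{|a|+m+2}$.
\end{lem}

\begin{proof}
This coefficient is $1/m!$ times a sum of products of $a,a+1,\ldots,a+m-1$ with $k$ factors
omitted. If $p\mid\delta$, its $p$-adic valuation is at least
$-mv_p(\delta)-v_p(m!)\ge-2mv_p(\delta)$. If $p\nmid\delta$, at least $\lfloor m/p^e\rfloor$
of these $m$ numbers are divisible by $p^e$ in $\Z_p$, for each $e\ge1$. The valuation is
then at least
$$
-\sum_{e\ge1}\min\big(k,\lfloor m/p^e\rfloor\big)
\ge-\sum_{e\ge1}\min\big(s,\lfloor 7Bn/p^e\rfloor\big)=-v_p(\Delta_{s,n}).
$$
Finally, for $|z|=1$ and $A=\lceil|a|\rceil+1$ we have
$|(a+z)_m|/m!\le\binom{A+m-1}{m}\le2^{A+m}$, and Cauchy's inequality concludes the proof.
\end{proof}

We call a real number $R$ {\em admissible} if $R=4$, or if $R\ge4$ and all $\varepsilon_i$
are equal to $-1$.

\begin{lem}\label{lem:growth}
If $R$ is admissible and $n$ is large, then $G$ is holomorphic on the polydisc
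$|x|\le(R+1)n$, $|y|\le1$, where it satisfies
$|G(x,y)|\le e^{CR^2n}\,|n^{\beta x+rN}|$.
\end{lem}

\begin{proof}
Let $A\ge1$ and $|z|\le An$. If $\re z\ge1$ then
$|\Gamma(z)|\le(\re z)^{\re z}\le A^{An}n^{\re z}$. For any $z$, Hankel's formula reads
$$
\frac1{\Gamma(z)}=\frac{n^{1-z}}{2i\pi}\int e^{nw}w^{-z}\,\dd w,
$$
where the contour consists of the unit circle and both sides of $(-\infty,-1]$. On this
contour $|w^{-z}|\le e^{\pi An}|w|^{An}\le e^{\pi An}(2A)^{An}e^{n|w|/2}$, so that
$|1/\Gamma(z)|\le e^{CA^2n}n^{-\re z}$. We apply these bounds to
$z=a_i+b_ix+b'_iy+\varepsilon_iN$, with $A=CR$. If $\varepsilon_i=1$ then $R=4$, and
$\re z\ge Bn-|a_i|-|b'_i|\ge1$ as required.
\end{proof}

\section{Stable spaces of differential operators}\label{sec:stable}

This section is the only place where the hypothesis on $\nu_{f_1},\ldots,\nu_{f_q}$ is used,
through Lemma~\ref{lem:normal}. For $\lambda=(\lambda_1,\lambda_2)$ we write
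$\partial^\lambda=\partial_x^{\lambda_1}\partial_y^{\lambda_2}$ and
$|\lambda|=\lambda_1+\lambda_2$. Let $\calD_L$ be the $\Q(x)$-vector space with basis
$(\partial^\lambda)_{|\lambda|\le L}$. An element $D=\sum P_\lambda(x)\partial^\lambda$ sends
a function $Y(x,y)$ to the function of one variable
$$
(DY)(x):=\sum_\lambda P_\lambda(x)\,(\partial^\lambda Y)(x,0).
$$
By Leibniz' formula there is an element $\tau D\in\calD_L$ such that, for any $Y$,
\begin{equation}\label{eq:tau}
\big((\tau D)Y\big)(x)=\frac1{\rho(x,0)}\sum_\lambda P_\lambda(x+1)\,
\big(\partial^\lambda(\rho Y)\big)(x,0).
\end{equation}
The map $\tau$ is additive, and $\tau(P(x)D)=P(x+1)\,\tau D$. The coefficients of
$\tau\partial^\lambda$ are integer multiples of the functions
$(\partial^\mu\rho/\rho)(x,0)$ with $|\mu|\le|\lambda|$. Each of these is a linear
combination of products of $|\mu|$ inverses of linear factors of $\Pi$. Hence
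\begin{equation}\label{eq:deg}
\Pi^L\,\tau\partial^\lambda\ \text{ has polynomial coefficients of degree at most } rBL
\qquad(|\lambda|\le L).
\end{equation}
Letting $u_1=(\partial_x\rho/\rho)(x,0)$ and $u_2=(\partial_y\rho/\rho)(x,0)$, we have
\begin{equation}\label{eq:tau2}
\tau\partial^\lambda=\partial^\lambda+\lambda_1u_1\partial^{\lambda-(1,0)}
+\lambda_2u_2\partial^{\lambda-(0,1)}+\big(\text{terms of order}\le|\lambda|-2\big).
\end{equation}

For $g\in\Q(x)$ and $\xi\in\Q$, let $\Res_\xi g\in\Q$ be the sum of the residues of $g$ at
all points of $\xi+\Z$. Clearly $\Res_\xi(g(x+1)-g(x))=0$. Since $I_i$ is a complete set of
residues modulo $b_i$, exactly one of the factors of $\Pi$ with index $i$ vanishes at a
point of $\xi+\Z$ if $a_i+b_i\xi\in\Z$, and none does otherwise. Therefore
\begin{equation}\label{eq:res}
(\Res_\xi u_1,\Res_\xi u_2)=\bnu(\xi).
\end{equation}

\begin{lem}\label{lem:stable}
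Let $0\le d\le L$, and let $\calM$ be a $\Q(x)$-subspace of $\calD_L$ such that
$\tau\calM\subset\calM$. If $\calM$ does not contain $\calD_d$, then its codimension in
$\calD_L$ is at least $\frac12(L-d+1)(L-d+2)$.
\end{lem}

\begin{proof}
For $D=\sum P_\lambda\partial^\lambda$ put
$\sigma_k(D)=\sum_{|\lambda|=k}P_\lambda(x)U^{\lambda_1}V^{\lambda_2}$, and let
$\calS_k=\sigma_k(\calM\cap\calD_k)$. By \eqref{eq:tau2}, the $\Q(x)$-vector space $\calS_k$
is stable under $x\mapsto x+1$. Its reduced echelon basis is unique, so this basis has
$1$-periodic, hence constant, coefficients. Thus $\calS_k=\Q(x)\otimes S_k$, where $S_k$ is a
$\Q$-vector space of binary forms of degree $k$.

Let $k\ge1$ and $P\in S_k$. Choose $D\in\calM\cap\calD_k$ with $\sigma_k(D)=P$, and put
$Q(x)=\sigma_{k-1}(D)$. Then $\tau D-D\in\calM\cap\calD_{k-1}$, and \eqref{eq:tau2} yields
$$
u_1\frac{\partial P}{\partial U}+u_2\frac{\partial P}{\partial V}+Q(x+1)-Q(x)
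\in\Q(x)\otimes S_{k-1}.
$$
We apply $\Res_\xi$ to the coefficients. By \eqref{eq:res} and Lemma~\ref{lem:normal}, we
find that $\partial P/\partial U$ and $\partial P/\partial V$ both belong to $S_{k-1}$.

Let $S_k^\perp$ be the orthogonal of $S_k$ for the perfect pairing
$\langle Q,P\rangle=Q(\partial_U,\partial_V)P$ on forms of degree $k$. We have just proved
that $US_{k-1}^\perp+VS_{k-1}^\perp\subset S_k^\perp$. If $S_k^\perp=0$ for all $k\le d$,
then $\calM\supset\calD_d$ by induction on the order. Otherwise some $S_k^\perp$ with
$k\le d$ contains a non-zero form. Its multiples show that $\dim S_l^\perp\ge l-d+1$ for
$d\le l\le L$. The codimension of $\calM$ is $\sum_{l=0}^L\dim S_l^\perp$, and the lemma
follows.
\end{proof}

\section{The Pad\'e problem $\PLn$ and the proof of Theorem~\ref{theo:1}}\label{sec:proof}

Since $F(0,0)\ne0$, it is enough to prove Theorem~\ref{theo:1} for large $s$. We fix such an
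$s$, and let $L=\lfloor s/2\rfloor$ and $d=\dim_\Q E_s(F)$. We may assume that
\begin{equation}\label{eq:hyp}
d\le L/8,
\end{equation}
because otherwise there is nothing to prove. Extend $F(0,0)$ to a basis of $E_s(F)$, and
divide this basis by a suitable integer. We obtain $\theta_1,\ldots,\theta_d$ and polynomials
$\Psi_1,\ldots,\Psi_d\in\Z[t,y]$ such that
\begin{equation}\label{eq:dec}
F(t,y)=\sum_{\alpha=1}^d\theta_\alpha\Psi_\alpha(t,y)+(\text{terms of degree}>s),
\end{equation}
with $\Psi_1(0,0)\ne0$ and $\Psi_\alpha(0,0)=0$ for $\alpha\ge2$. In what follows $n$ is
large in terms of all these data. For $0\le j<n$ we put
$$
Y_{\alpha,j}(x,y):=W_j(x-j,y)\,\Psi_\alpha(x-j,y).
$$
The problem $\PLn$ is to find polynomials $P_\lambda\in\Q[x]$ of degree at most $2n$, for
$|\lambda|\le L$, such that $D=\sum P_\lambda\partial^\lambda$ satisfies
\begin{equation}\label{eq:pade}
(DY_{\alpha,j})(x)=\gdo\big((x-j)^L\big)
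\end{equation}
for $2\le\alpha\le d$ and $0\le j<n$. The {\em remainder} of a solution is the family of the
classes of $DY_{1,j}$ modulo $(x-j)^L$, for $0\le j<n$. It is an element of a $\Q$-vector
space of dimension $Ln$.

\begin{prop}\label{prop:1}
Let $g_0,\ldots,g_{n-1}\in\Q[x]$, with $g_j$ divisible by $(x-j)^r$. Then $\PLn$ has a
solution such that $DY_{1,j}\equiv g_j \bmod (x-j)^L$ for every $j$. In particular, the
remainders form a space of dimension at least $(L-r)n$.
\end{prop}

The point is that the degree bound $2n$ does not depend on $L$ or $d$. We prove
Proposition~\ref{prop:1} in \S\S~\ref{sec:first} and~\ref{sec:second}. By the {\em degree}
of an operator with polynomial coefficients, we mean the largest degree of its coefficients.

\subsection{First reduction}\label{sec:first}

Let $\calK$ be the $\Q[x]$-module of all $D\in\calD_L$ with polynomial coefficients that
satisfy \eqref{eq:pade} for all $0\le j<n$ and {\em all} $1\le\alpha\le d$. Let $\calK_K$ be
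the set of its elements of degree at most $K$, and $\calM_K$ the $\Q(x)$-span of $\calK_K$.
We claim that
\begin{equation}\label{eq:claim}
\calD_d\subset\calM_{2n}.
\end{equation}

By \eqref{eq:recW} we have $Y_{\alpha,j+1}(x+1,y)=\rho(x,y)Y_{\alpha,j}(x,y)$, so that
\eqref{eq:tau} gives
$$
\big((\tau D)Y_{\alpha,j}\big)(x)=\frac{(DY_{\alpha,j+1})(x+1)}{\rho(x,0)}
\qquad(0\le j\le n-2).
$$
The function $\rho(x,0)$ has no zero or pole in $[0,n]$. Together with \eqref{eq:deg}, this
shows that
$$
D\in\calK_K\ \Longrightarrow\ (x-n+1)^L\,\Pi^L\,\tau D\in\calK_{K+\omega},
\qquad\text{where }\omega=(rB+1)L;
$$
the first factor takes care of the conditions at $j=n-1$. Hence
$\tau\calM_K\subset\calM_{K+\omega}$.

Let $\mu=\dim\calD_L$. In the increasing sequence
$\calM_n,\calM_{n+\omega},\ldots,\calM_{n+(\mu+1)\omega}$, two consecutive terms are equal.
So there is an integer $K$ with $n\le K\le n+\mu\omega\le2n$ such that $\calM_K$ is stable
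under $\tau$. Counting unknowns and conditions, we get
$$
\mu(K+1)-dLn\le\dim_\Q\calK_K\le(K+1)\dim_{\Q(x)}\calM_K.
$$
The upper bound holds because an element of $\calM_K$ is determined by $\dim\calM_K$
suitably chosen coefficients. By \eqref{eq:hyp}, the codimension of $\calM_K$ is therefore
less than
$$
dL\le L^2/8<\tfrac12(L-d+1)(L-d+2).
$$
Lemma~\ref{lem:stable} yields $\calD_d\subset\calM_K$, which proves \eqref{eq:claim}.

\subsection{Second reduction}\label{sec:second}

We now solve the problem with no restriction on the degree, and then lower the degree by
means of \eqref{eq:claim}.

Fix $j$, and let $e\le r$ be the order of $W_j(t,0)$ at $t=0$. The series
$\eta_\alpha(t)=Y_{\alpha,j}(j+t,0)$ has order exactly $e$ if $\alpha=1$, and lies in
$t^{e+1}\Q[[t]]$ if $\alpha\ge2$. For a non-zero $\eta\in t^{e+1}\Q[[t]]$, the operator
$$
t\frac{\dd}{\dd t}-\frac{t\eta'(t)}{\eta(t)}
$$
has coefficients in $\Q[[t]]$, annihilates $\eta$, and preserves $t^{e+1}\Q[[t]]$. It sends a
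series of order exactly $e$ to a series of order exactly $e$, because the order of $\eta$ is
different from $e$. Composing at most $d-1$ such operators, we obtain one that annihilates
$\eta_2,\ldots,\eta_d$ and sends $\eta_1$ to a series of order $e$. After multiplying it on
the left by a power series, we may assume that it sends $\eta_1$ to $g_j(j+t)$.

We do this for each $j$. By the Chinese remainder theorem, there is an operator
$D_0=\sum_{k<d}P_k(x)\partial_x^k$ with polynomial coefficients which agrees with the $j$-th
local operator modulo $(x-j)^L$, for every $j$. It meets all requirements of
Proposition~\ref{prop:1} except the bound on the degree.

By \eqref{eq:claim} we can write $D_0=\sum_ih_iD_i$, with $D_i\in\calK_{2n}$ and
$h_i\in\Q(x)$. Let $[h_i]$ be the polynomial part of $h_i$, and
$$
D:=D_0-\sum_i[h_i]D_i=\sum_i\big(h_i-[h_i]\big)D_i.
$$
The first expression shows that $D$ has polynomial coefficients and that $D-D_0\in\calK$.
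The second one shows that these coefficients are $\gdo(x^{2n-1})$ at infinity. This proves
Proposition~\ref{prop:1}.

\subsection{The matrices attached to $\PLn$}

For $\Psi\in\C[[t,y]]$ we define a matrix $\MM(\Psi)$. Its rows are indexed by the pairs
$(j,k)$ with $0\le j<n$, $0\le k<L$, and its columns by the pairs $(\lambda,m)$ with
$|\lambda|\le L$, $0\le m\le2n$. Its entries are
\begin{equation}\label{eq:entry}
\frac{\Delta_{s,n}^{r+1}}{w_j}\,\frac{\dd^k}{\dd t^k}
\bigg[\binom{j+t}{m}\big(\partial^\lambda(W_j\Psi)\big)(t,0)\bigg]_{t=0}.
\end{equation}
They depend linearly on the coefficients of $\Psi$ of degree at most $2L-1\le s$, and on no
others. Hence \eqref{eq:dec} gives
\begin{equation}\label{eq:MF}
\MM(F)=\sum_{\alpha=1}^d\theta_\alpha\,\MM(\Psi_\alpha).
\end{equation}
Lemma~\ref{lem:poch} applies, with $|a|\le Cn$, to $\binom{j+t}{m}$ and to each of the $r$
factors of $W_j/w_j$, where we substitute $z=b_it+b'_iy$. When we expand \eqref{eq:entry},
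the number of terms and the integer factors produced by differentiation are bounded in terms
of $s$. Therefore the matrices $\MM(\Psi_\alpha)$ have {\em integer} entries. Moreover there
is a constant $C_1$, independent of $s$, such that for large $n$ the number
$$
X:=\exp(C_1n\log s)
$$
is an upper bound for $\Delta_{s,n}^{r+1}$ and for the moduli of all entries of the matrices
$\MM(\Psi_\alpha)$ and $\theta_1^{-1}\MM(F)$.

The matrix $\MM(F)$ comes from a holomorphic function, and so it is close to a matrix of
small rank.

\begin{lem}\label{lem:rank}
Let $R$ be admissible. If $n$ is large then, for any integer $J\ge1$, we can write
$\theta_1^{-1}\MM(F)=\mathbf{A}+\mathbf{E}$, where $\mathbf{A}$ has rank at most $J$ and the
entries of $\mathbf{E}$ have modulus at most $X\,e^{C_2R^2n}R^{-J}$.
\end{lem}

\begin{proof}
Let
$$
H_{\lambda,m}(x):=n^{-\beta x-rN}\binom xm(\partial^\lambda G)(x,0).
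$$
By Lemma~\ref{lem:growth} and Cauchy's inequality, $|H_{\lambda,m}(x)|\le e^{CR^2n}$ for
$|x|\le Rn$. By \eqref{eq:GW}, the entry \eqref{eq:entry} of $\MM(F)$ is
$\varphi_{j,k}(H_{\lambda,m})$, where
$$
\varphi_{j,k}(H):=\frac{\Delta_{s,n}^{r+1}}{e^{cj}w_j}\,\frac{\dd^k}{\dd x^k}
\Big[n^{\beta x+rN}H(x)\Big]_{x=j}.
$$
Using \eqref{eq:wj} and Cauchy's inequality on the circle $|x-j|=1$, we get
$$
|\varphi_{j,k}(H)|\le Xe^{Cn}\sup_{|x|\le n}|H(x)|.
$$
Now write $H_{\lambda,m}$ as the sum of its Taylor polynomial of degree less than $J$ at $0$
and a tail. The polynomials lie in a space of dimension $J$, so they contribute a matrix of
rank at most $J$. The tails are bounded by $2e^{CR^2n}R^{-J}$ for $|x|\le n$, and the lemma
follows.
\end{proof}

\subsection{The determinant}

Let $h'$ be the rank of the family of all rows of $\MM(\Psi_2),\ldots,\MM(\Psi_d)$, and let
$h+h'$ be the rank after adding the rows of $\MM(\Psi_1)$. We identify the column
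$(\lambda,m)$ with the operator $\binom xm\partial^\lambda$. The common kernel of
$\MM(\Psi_2),\ldots,\MM(\Psi_d)$ is then the space of solutions of $\PLn$, and $h$ is the rank
of $\MM(\Psi_1)$ on this space. By Proposition~\ref{prop:1},
$$
(L-r)n\le h\le Ln,\qquad h+h'\le dLn.
$$
Choose $h'$ rows that form a basis of the span of the first family. Add $h$ rows of
$\MM(\Psi_1)$, and choose $h+h'$ columns, in such a way that the resulting determinant
$\Omega$ is not zero. It is an integer, so $|\Omega|\ge1$.

By \eqref{eq:MF}, each row of $\theta_1^{-1}\MM(F)$ differs from the corresponding row of
$\MM(\Psi_1)$ by a linear combination of the $h'$ rows chosen first. We may therefore replace
the last $h$ rows of $\Omega$ with rows of $\theta_1^{-1}\MM(F)$, without changing its value.

We apply Lemma~\ref{lem:rank} with $J=\lfloor h/2\rfloor$, taking $R=4$ for part $(i)$ of
Theorem~\ref{theo:1} and $R=s^{1/4}$ for part $(ii)$. Since $s$ is large we have
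$J\ge sn/7$, and so $e^{C_2R^2n}\le R^{J/2}$ in both cases. The entries of $\mathbf{E}$ are
thus at most $XR^{-J/2}$ in modulus, and those of $\mathbf{A}$ at most $2X$. We expand
$\Omega$ by multilinearity in the last $h$ rows. Among the $2^h$ terms, those with more than
$J$ rows of $\mathbf{A}$ vanish. The others contain at least $h-J\ge J$ rows of $\mathbf{E}$.
Hence
$$
1\le|\Omega|\le2^{Ln}\,(dLn)!\,(2X)^{dLn}\,R^{-J^2/2}.
$$
We take logarithms, divide by $n^2$, and let $n\to\infty$ with $s$ fixed. This gives
$$
d\ge\frac{(L-r)^2}{8C_1L}\cdot\frac{\log R}{\log s}.
$$
Since $L=\lfloor s/2\rfloor$, the choice $R=4$ proves $(i)$ and the choice $R=s^{1/4}$ proves
$(ii)$. The proof of Theorem~\ref{theo:1} is complete.

\section{Beyond Gamma quotients: odd zeta values}\label{sec:beyond}

One would like to prove that $\zeta(3),\zeta(5),\ldots,\zeta(s)$ span a space of dimension
$\gg s/\log s$, and to have the same bound in Corollary~\ref{coro:1}. We have proved neither
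statement. Both concern a function of a single variable, and the obstacle is visible in
\S~\ref{sec:first}. In one variable, $\calD_L$ has dimension $L+1$ instead of
$\frac12(L+1)(L+2)$. To satisfy $dLn$ conditions one then needs polynomials of degree about
$dn$. This multiplies $\log X$ by $d$, so that the final inequality bounds only $d^2$ from
below.

What is needed is a larger supply of functions that are holomorphic near $[0,n]$, and whose
Taylor coefficients at the integers are linear forms of small height in the odd zeta values.
For Gamma quotients, the second variable provides such a supply at no cost. It would be
interesting to know whether the Pad\'e problems with multiple polylogarithms
of~\cite{firi,sorokin} can play the same role for zeta values.

\def\refname{Bibliography}
\end{document}
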